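\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathbf C}

\title{\sc unstable minimal hypersurfaces \\ asymptotic to area-minimising cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
A minimal hypersurface that is asymptotic, with multiplicity one, to a hyperplane or to an area-minimising quadratic cone is itself area-minimising. In every sufficiently high dimension we find a strictly stable, strictly minimising cone for which this fails. The smooth embedded minimal hypersurfaces asymptotic to it have unbounded Morse index, even with their topology fixed, and they degenerate to a stationary varifold that is singular along a sphere of codimension three. The same cone is the asymptotic cone of a stable hypersurface that does not minimise area.
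\end{abstract}

\section{Introduction}

A minimal hypersurface $\Sigma^n\subset\R^{n+1}$ is \emph{stable} if its Jacobi operator $\cJ=\Delta+|A|^2$ is nonpositive on compactly supported functions, and \emph{area-minimising} if no compact modification decreases its area. Let $\C$ be a minimal cone that is \emph{regular}, i.e., smooth away from the origin. We say that $\Sigma$ is \emph{asymptotic to} $\C$ if $\lambda\Sigma\to\C$ as varifolds, with multiplicity one, as $\lambda\downarrow0$.

If $\Sigma$ minimises area then so does $\C$. In the other direction, Hardt-Simon \cite{HS} showed that each side of a regular minimising cone is foliated by smooth minimising hypersurfaces asymptotic to it. Chan \cite{chan} constructed further examples with prescribed behaviour at infinity, following the local theory of Caffarelli-Hardt-Simon \cite{CHS}.

For the simplest cones there is a complete classification. A minimal hypersurface asymptotic to a hyperplane is a hyperplane, by the monotonicity formula. Simon-Solomon \cite{SiSo} proved that one asymptotic to a minimising quadratic cone is a translate of the cone or of a Hardt-Simon leaf; see also Mazet \cite{mazet}. Edelen-Spolaor \cite{ES} proved the corresponding local statement: a stationary integral varifold close enough to such a cone is a $C^{1,\alpha}$ perturbation of the cone or of a leaf. For a general cone that is strictly stable and strictly minimising (these terms are recalled in Sections \ref{cone_sect} and \ref{barrier_sect}), Hardt-Simon \cite{HS} showed that a minimal hypersurface having it as multiplicity one tangent cone at an isolated singularity minimises area near that point. These results lead to the following question.

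\begin{quote}
If a minimal hypersurface is asymptotic to an area-minimising cone, must it be area-minimising? Failing that, does the cone control its Morse index, or the size of its singular set?
\end{quote}

We show that the answer to each part is no, even for cones that are regular, strictly stable and strictly minimising.

\begin{thm}[Unbounded index over a minimising cone]
\label{main_thm}
For every sufficiently large $n$ there is a regular, strictly stable, strictly minimising cone $\C^n\subset\R^{n+1}$, and a sequence of smooth, properly embedded minimal hypersurfaces $\Sigma_i\subset\R^{n+1}$, such that
\begin{enumerate}
\item each $\Sigma_i$ is asymptotic to $\C$ and diffeomorphic to $S^{n-3}\times S^1\times\R^2$,
\item the Morse index of $\Sigma_i$ tends to infinity,
\item the $\Sigma_i$ converge to a stationary integral varifold that is asymptotic to $\C$ and whose singular set contains a round $(n-3)$-sphere.
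\end{enumerate}
\end{thm}

Here a point is singular if the support is not a smooth embedded hypersurface near it. By scaling down, we see that every varifold neighbourhood of $\C$ contains smooth minimal hypersurfaces of arbitrarily large index. It also contains stationary varifolds whose singular set has dimension at least $n-3$, whereas for a minimiser the dimension is at most $n-7$. In particular, the theorems of \cite{SiSo, ES} do not extend to all strictly stable, strictly minimising cones.

Assuming stability does not restore a positive answer to the first part of the question.

\begin{thm}[Stable but not minimising]
\label{stable_thm}
For the same cone $\C$ there is a smooth, connected, properly embedded, stable minimal hypersurface that is asymptotic to $\C$ and is not area-minimising. It carries a positive Jacobi field that is square integrable.
\end{thm}

Both proofs use mean curvature flow. For large $N$, an $SO(N)$-invariant minimal hypersurface in $\R^N\times\R^3$ approximately traces out a flow of surfaces in $\R^3$, with time running towards the axis $\{0\}\times\R^3$. Our cone corresponds to a self-shrinking torus that vanishes on reaching the axis. We construct minimal ends, asymptotic to this cone, along which the torus vanishes a little earlier. If we make the torus slightly thinner then it disappears with its hole open, while if we make it slightly thicker then the hole closes. A continuous family of smooth symmetric hypersurfaces cannot pass from one behaviour to the other, and a degree argument turns this into a loss of compactness.

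We build the cone in Section \ref{cone_sect} and the ends in Section \ref{ends_sect}, and locate hypersurfaces with these ends in Section \ref{barrier_sect}. Theorems \ref{main_thm} and \ref{stable_thm} are proved in Sections \ref{index_sect} and \ref{stable_sect}. The argument gives no explicit value for the dimension.

\begin{rmk}
The use of minimal hypersurfaces to approximate mean curvature flow is Ilmanen's elliptic regularisation \cite{ilmanen}. Obtaining a parabolic equation from a large sphere factor goes back at least to Perelman \cite[\S 6]{perelman}, and the link between shrinkers and high-dimensional cones appears in Ilmanen-White \cite{IW}. The shrinking torus is due to Angenent \cite{angenent}. For thin and thick tori see Soner-Souganidis \cite{SoSo}, and for one-sided perturbations of shrinkers see \cite{CCMS}. Minimal hypersurfaces of spheres of the type of our link were constructed by Lai-Wei \cite{LW}, and Zhang \cite{zhang} showed that infinite families of them span minimising cones. We construct the cone directly because we need control that is uniform in the dimension. The degree argument is in the spirit of White \cite{white_degree}.
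\end{rmk}

\section{Mean curvature flow as a high-dimensional limit}

Set $n=N+2$ and write points of $\R^{n+1}$ as $X=(y,x)\in\R^N\times\R^3$. The group $G=SO(N)\times SO(2)$ acts, with $SO(2)$ rotating $\R^3$ about the $x_3$-axis. The fixed set of $SO(2)$ is
$$W:=\{x_1=x_2=0\}.$$
Define $\ep:=2/N$ and $\tau:=|y|^2/(2N)$. Given $a\in\R$, on the region $\tau>a$ we set
\begin{equation}
\label{coords}
\si:=\log(\tau-a),\qquad \xi:=e^{-\si/2}x,\qquad \eta:=\ep(1+ae^{-\si}).
\end{equation}
The level sets of a function $F$ have mean curvature $\cM F/|DF|$, where
$$\cM F:=\Delta F-\frac{D^2F(DF,DF)}{|DF|^2}.$$
Suppose $F=F(\si,\xi)$. Write $\nabla$ for the gradient in $\xi$, and $\cD:=\partial_\si-\frac12\xi\cdot\nabla$, so that $F_\tau=e^{-\si}\cD F$. With $r=|y|$ we have $\tau_r^2=\ep\tau$ and $\tau_{rr}=\ep/2$, and the chain rule gives
\begin{equation}
\label{M_formula}
e^\si\cM F=\left(1-\frac\ep2\right)\cD F+\operatorname{tr}B-\frac{B(P,P)}{|P|^2},
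\end{equation}
where
$$P=\begin{pmatrix}\sqrt\eta\,\cD F\\ \nabla F\end{pmatrix},\qquad
B=\begin{pmatrix}\eta(\cD^2F-\cD F)+\frac\ep2\cD F&\sqrt\eta\,(\nabla\cD F)^T\\ \sqrt\eta\,\nabla\cD F&\nabla^2F\end{pmatrix}.$$
Where $\nabla F\neq0$, the right-hand side of \eqref{M_formula} is smooth in $\ep$ and $\eta$, because the square roots occur in pairs. For $\ep=\eta=0$, its vanishing says that the level sets move by mean curvature flow with time $-\tau$. Formula \eqref{M_formula} is unchanged if we replace $x$ by $x-x_0$ in \eqref{coords}.

\section{The doughnut cone}
\label{cone_sect}

When $a=0$, a surface in $\xi$-space determines a cone in $\R^{n+1}$. In this section we find tori for which that cone is minimal. We follow Angenent's shooting method \cite{angenent}, keeping track of a change of sign so that the conclusion survives perturbation.

\begin{lem}
\label{torus_lem}
Every sequence $N\to\infty$ has a subsequence along which there are embedded tori of revolution $T_N\subset\R^3$ such that
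$$\C=\C_N:=\{(y,\sqrt\tau\,\xi)\ :\ y\in\R^N,\ \xi\in T_N\}$$
is minimal, and $T_N$ converges smoothly to an embedded torus of revolution $T$ satisfying $H=\frac12\xi\cdot\nu$.
\end{lem}

\begin{proof}
Let $z=\xi_3$, and let $q$ be the distance from the axis of rotation. A unit-speed profile curve generates a solution of $H=\frac12\xi\cdot\nu$ if
\begin{equation}
\label{ode}
z'=\cos\omega,\qquad q'=-\sin\omega,\qquad \omega'=\left(\frac q2-\frac1q\right)\cos\omega+\frac z2\sin\omega.
\end{equation}
We start at $(z,q,\omega)=(0,R,0)$ with $R>\sqrt2$. Call $R$ \emph{good} if the solution returns to $z=0$ at some time $\ell>0$, with $q(\ell)>0$, and if $z>0$ and $0<\omega<\pi$ on $(0,\ell)$. The value $R=2$ gives the sphere, and is not good.

While $z>0$, the angle $\omega$ can cross $\frac\pi2$ only upwards, so on a good arc $z$ increases and then decreases. The return is transverse because the plane $z=0$ is a solution. While $0<\omega<\pi$ we also have
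\begin{equation}
\label{flux}
\frac{d}{dq}\left(qe^{-q^2/4}\cos\omega\right)=\frac12qe^{-q^2/4}z\sin\omega.
\end{equation}

\emph{Large $R$ is good.} For times in $[0,1]$, and as long as $\omega\leq\frac\pi2$, we have
$$R\geq\omega'\geq\frac R4\cos\omega+\frac z2\sin\omega.$$
Thus $z\leq2\pi/R$, while $z\geq1/(2R)$ after time $1/R$. By time $\frac12$ the first term has made $\frac\pi2-\omega$ exponentially small in $R$, and the second term closes the remaining gap before time $1$. So $\omega=\frac\pi2$ at some $q=q_1\geq R-1$.

Afterwards, integrating \eqref{flux} from $q$ to $q_1$ gives $|\cos\omega|\leq2\pi/(Rq)$ as long as $z>0$ and $\omega<\pi$. For fixed $q_0\in(0,1)$ and large $R$, this is at most $\frac12$ while $q\geq q_0$. Suppose $z$ stays positive until $q=q_0$, and let $z_1$ be its value at $q=1$. The part of the integral over $[1,2]$ shows that $dz/dq\geq|\cos\omega|\geq cz_1/q$ on $[q_0,1]$, with $c>0$ universal. Hence $1\geq c\log(1/q_0)$, which is false for small $q_0$. Therefore large $R$ is good, with $\omega(\ell)<\pi$.

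\emph{The good set is closed in $(\sqrt2,\infty)$.} On a good arc we have
\begin{equation}
\label{wedge}
z\leq\pi q\qquad\text{wherever }q\leq1.
\end{equation}
Indeed, once $q\leq q_0\leq1$ and $\omega\geq\frac\pi2$ we have $\omega'\geq|z'|/(2q_0)$, so $z$ can decrease by at most $\pi q_0$.

Now take good values $R_i\to R>\sqrt2$, with return times $\ell_i\to\ell\in(0,\infty]$. Before time $\ell$, the limit solution satisfies \eqref{wedge}, $z\geq0$ and $0\leq\omega\leq\pi$. The last two sets of inequalities are strict at positive times, since otherwise the solution would be the plane or the cylinder $q=\sqrt2$. If $q$ tended to zero then \eqref{flux} would give $\cos\omega>0$ throughout, contradicting \eqref{wedge}. So $q$ is bounded below, and it remains to see that $\ell<\infty$.

If $\omega$ ever exceeds $\frac\pi2$ then $z$ is uniformly bounded on the approximating arcs, and so is $\ell_i\leq R_i+2\max z$. Otherwise $\ell=\infty$ forces $z\to\infty$ and $q\downarrow q_\infty>0$. Integrating the identity $(\omega+zq/2)'=(q-1/q)z'$ and dividing by $z$ gives $q_\infty=\sqrt2$. But then $\omega'\geq0$, so $q$ decreases at a definite rate, which is absurd.

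\emph{Conclusion.} Let $[R_*,\infty)$ be the maximal unbounded interval of good values, so $R_*>2$. The first return is transverse and depends smoothly on $R$ in a neighbourhood of this interval. There are values $R_-<R_*$ arbitrarily close to $R_*$ that are not good. This is only possible if $\omega(\ell)=\pi$ for $R_*$. In that case $\omega'(\ell)>0$, since the solution is not the cylinder, and so the return angle for $R_-$ exceeds $\pi$.

We thus have a compact interval of values of $R$ whose first return arcs are embedded, and over which the return angle minus $\pi$ changes sign. By \eqref{M_formula} with $\eta=\ep$, the profile equation for a minimal cone is a smooth $O(\ep)$ perturbation of \eqref{ode}, and it is symmetric under $z\mapsto-z$. For large $N$ it therefore has an embedded arc with return angle $\pi$. Reflecting this arc gives $T_N$, and we pass to a subsequence along which the starting values converge.
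\end{proof}

It suffices to prove our theorems for large $N$ along any such subsequence. Until the end of Section \ref{barrier_sect}, constants are independent of $N$, and $o(1)$ refers to $N\to\infty$ unless we say otherwise.

Let $d_T$ be the signed distance to $T$, positive outside, and let $\theta(\xi)\in T$ be the nearest point. Fix $\delta\in(0,\frac14)$ so that both are smooth where $|d_T|\leq4\delta$, and so that $\{d_T\leq4\delta\}$ misses the axis of rotation. By the \emph{graph} of a function $h(\si,\theta)$ with $|h|\leq\delta$ we mean the zero set of
$$d:=d_T(\xi)-h(\si,\theta(\xi)).$$
All such functions will be rotation invariant. Let $\cH(h)$ be the value of $-e^\si\cM d$ on the graph, which is then minimal precisely when $\cH(h)=0$. By \eqref{M_formula},
\begin{equation}
\label{H_structure}
\cH(h)=\Phi\big(\ep,\eta,\theta,h,h_\si,\nabla h,\nabla^2h,\eta\nabla h_\si,\eta h_{\si\si}\big)
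\end{equation}
for a smooth function $\Phi$ that does not depend on $N$. When all arguments other than $\theta$ are zero, $\Phi$ vanishes, and its linearisation in the last six arguments is
\begin{equation}
\label{H_linear}
\eta h_{\si\si}+h_\si+Lh+v(\theta)\cdot\eta\nabla h_\si,\qquad L:=\Delta_T-\tfrac12\xi\cdot\nabla+|A_T|^2+\tfrac12,
\end{equation}
for some smooth vector field $v$. The operator $L$ is self-adjoint for the Gaussian weight. Its largest eigenvalue $\mu>\frac12$ is simple, with eigenfunction $\psi>0$.

For $a=0$, the cone $\C$ is the graph of a function $h^\circ(\theta)$ that tends smoothly to zero as $N\to\infty$. Let $\mathcal L^\circ$ be the linearisation of $\cH$ there. The operators $\psi'\mapsto e^{\mu'\si}\mathcal L^\circ(e^{-\mu'\si}\psi')$ on $T$ converge to $L-\mu'$, smoothly in $\mu'$. Because $\mu$ is simple, the implicit function theorem gives $\mu_N\to\mu$ and $\psi_N\to\psi$ such that
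$$j:=e^{-\mu_N\si}\psi_N>0\qquad\text{satisfies}\qquad\mathcal L^\circ j=0.$$
A variation $k$ of $h^\circ$ moves $\C$ with normal speed $e^{\si/2}k$ times a positive function of $\theta$. Writing $\rho=|X|$, we therefore obtain from $j$ a positive homogeneous Jacobi field $\rho^{\ga_+}\varphi$ on $\C$, where $\varphi$ is a function on the link. For every $\ga\in\R$,
\begin{equation}
\label{indicial}
\cJ(\rho^\ga\varphi)=(\ga-\ga_+)(\ga-\ga_-)\rho^{\ga-2}\varphi,\qquad\ga_+=1-2\mu_N,\quad\ga_-=-N-\ga_+.
\end{equation}
For large $N$ we have $\ga_-<\ga_+$, which is to say that $\C$ is \emph{strictly stable}. As $\varphi$ is the first eigenfunction of the link, no indicial root of $\cJ$ lies in $(\ga_-,\ga_+)$.

\section{A family of minimal ends}
\label{ends_sect}

We now perturb $\C$ near infinity using two parameters. The parameter $a$ of \eqref{coords} shifts the time at which the torus vanishes, and $t$ changes its thickness.

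\begin{lem}[Minimal ends]
\label{ends_lem}
There exist $a_0\in(0,\frac12)$ and $\bar t>0$ such that for large $N$, and each $p=(a,t)$ with $|a|<2a_0$ and $|t|<\bar t$, there is a solution $h_p$ of $\cH(h_p)=0$ on $[0,\infty)\times T$ with the following properties.
\begin{enumerate}
\item The map $p\mapsto h_p$ is smooth for the $C^3$ norm, and $h_p\to h^\circ$ in $C^3$ as $\si\to\infty$, uniformly in $p$.
\item $\|h_p\|_{C^2}\leq C|t|+o(1)\leq\delta/4$.
\item $\frac12j\leq\partial_th_p\leq2j$.
\item If $a=0$ then $(h_p-h^\circ)/j\to t$ as $\si\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_\alpha$ be the space of invariant functions $k$ with $e^{\alpha\si}k\in H^3(\R\times T)$. Let $X_\alpha$ be the space normed by the sum of the $Y_\alpha$ norms of
$$k,\quad k_\si,\quad\nabla k,\quad\nabla^2k,\quad\sqrt\ep\,\nabla k_\si,\quad\ep k_{\si\si}.$$
If $\alpha$ is not an eigenvalue of $L$ then we claim that
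$$\cP:=\ep\partial_\si^2+\partial_\si+L:X_\alpha\to Y_\alpha$$
is invertible, uniformly for small $\ep$. On $e^{(i\omega-\alpha)\si}$ times an eigenfunction of $L$ with eigenvalue $\lambda$, it multiplies by
$$m=(\lambda-\alpha+\ep\alpha^2-\ep\omega^2)+i\omega(1-2\ep\alpha).$$
We always have $|m|\geq|\omega|/2$. If $\lambda<\alpha$ then $-\operatorname{Re}m\geq c(1+|\lambda|)+\ep\omega^2$. For the finitely many $\lambda>\alpha$ we have $\ep\omega^2\leq|m|+C$, and $\operatorname{Re}m\geq c$ when $|\omega|\leq1$. Hence
$$|m|\geq c(1+|\omega|+|\lambda|+\ep\omega^2),$$
and the claim follows from Plancherel's theorem.

Let $\chi(\si)$ be a cut-off function that vanishes for $\si\leq-1$ and equals one for $\si\geq0$. The space $H^3(\R\times T)$ is an algebra and embeds in $C^1$. By \eqref{H_structure} and \eqref{H_linear}, for each $\beta$ we have
\begin{equation}
\label{small}
\big\|\chi\big(D\cH(h^\circ+k)-\cP\big)\big\|_{X_\beta\to Y_\beta}\leq C\big(|a|+\|k\|+o(1)\big),
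\end{equation}
provided the $X_0$ norm $\|k\|$ of $k$ over $\si\geq-1$ is small. The last term of \eqref{H_linear} contributes only $O(\sqrt\ep)$ here.

Fix $\alpha\in(0,\frac12)$ that is not an eigenvalue. Since $h^\circ$ is an exact solution when $\eta=\ep$, the function $\chi\cH(h^\circ)$ and its derivatives are $O(\ep e^{-\si})$. For small $a_0$, the contraction mapping theorem and \eqref{small} give a solution $k\in X_\alpha$ of
$$\cP k+\chi\big(\cH(h^\circ+k)-\cP k\big)=0,$$
with norm $O(\ep)$. It depends smoothly on $a$, and vanishes if $a=0$.

Next set $\beta:=\mu+\alpha/2$, which is not an eigenvalue, and look for $l\in X_\beta$ with
\begin{equation}
\label{second}
\cP l+\chi\big(\cH(h^\circ+k+tj+l)-\cP l\big)=0.
\end{equation}
When $t=0$ and $l=0$, the left-hand side is supported in $-1\leq\si\leq0$ and has norm $O(\ep)$. Its derivative in $t$ is
$$\chi\big(D\cH(h^\circ+k+tj+l)-\mathcal L^\circ\big)j.$$
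This is $e^{-\mu_N\si}$ times a function supported in $\si\geq-1$ whose $Y_\alpha$ norm is at most $C(\ep+|t|+\|l\|_{X_\beta})$. As $\beta<\mu_N+\alpha$, the derivative obeys the same bound in $Y_\beta$.

Using \eqref{small} again, we obtain for small $|t|$ a solution of \eqref{second} that depends smoothly on $p$ and satisfies
$$\|l\|_{X_\beta}\leq C(\ep+t^2),\qquad\|\partial_tl\|_{X_\beta}\leq C(\ep+|t|).$$
Put $h_p:=h^\circ+k+tj+l$. Our norms control weighted $C^2$ norms uniformly in $N$, and weighted $C^3$ norms for each fixed $N$. Since $\beta>\mu_N$, the four properties follow if $\bar t$ is small.
\end{proof}

\section{Barrier arguments}
\label{barrier_sect}

Call a closed set $A$ \emph{subminimal} at $X\in A$ if $\cM F(X)\leq0$ whenever $F$ is a $C^2$ function with $DF(X)\neq0$ whose restriction to $A$ has a local maximum at $X$. The support of an $n$-varifold is subminimal wherever the varifold is stationary \cite{white_mp}. We call $A$ \emph{confined} if $A\cap\{\tau\leq c\}$ is bounded for every $c$.

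Fix a smooth, odd, nondecreasing function $\zeta$ with $|\zeta|\leq2\delta$ that is the identity on $[-\delta,\delta]$ and constant on $[2\delta,\infty)$. Given $h$, the truncated distance $Z:=\zeta(d)$ from its graph extends by constants to all $\xi\in\R^3$.

\begin{lem}[Comparison]
\label{comp_lem}
There exists $K_0$ with the following property. Let $I$ be $[\si_-,\si_+]$ or $[\si_-,\infty)$, let $K\geq K_0$, and put $\phi:=e^{-K(\si-\si_-)}$. Suppose that on $I\times T$,
$$\|h\|_{C^2}\leq\delta,\qquad\ep\leq\eta\leq K^{-2},\qquad|\cH(h)|\leq\phi.$$
Let $A$ be confined, and subminimal wherever $\si\in I$ and $Z\neq0$. If $Z\leq\phi$ on $A$ at $\si=\si_+$ (respectively, for all large $\si$), then $Z\leq\phi$ on $A$ for all $\si\in I$. The same holds with $-Z$ in place of $Z$.
\end{lem}

\begin{proof}
If not, then $Z/\phi$ attains a maximum $\Lambda>1$ on $A\cap\{\si\in I\}$. It does so with $\si$ in the interior of $I$, because $Z<1=\phi$ at $\si_-$. Put $F:=Z-\Lambda\phi$, and let $z>\phi$ be the value of $Z$ at the maximum point. There we have
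$$\cD F=\cD Z+Kz,\qquad\cD^2F=\cD^2Z-K^2z,$$
and the other derivatives in \eqref{M_formula} are those of $Z$. These are bounded, and so is $B$.

If $z\geq\delta$ then for large $K_0$ we have $\cD F>0$ and $e^\si\cM F\geq\frac12K\delta-C>0$.

If $z<\delta$ then $Z=d$ nearby. We compare \eqref{M_formula} for $F$ with \eqref{M_formula} for $d$ at the point of the graph that has the same $\si$ and $\theta$. The derivatives of $d$ up to order two differ by $O(z)$ between the two points. As $\eta K^2\leq1$, both $P$ and $B$ change by $O(z)$, and $|P|\geq|\nabla d|\geq1$ at both points. Thus for large $K_0$,
$$e^\si\cM F\geq\tfrac12Kz-Cz-|\cH(h)|>0.$$
Either case contradicts subminimality. The proof for $-Z$ is the same.
\end{proof}

We recall the following from Hardt-Simon \cite[\S\S1--3]{HS}. If $\C$ is regular and minimising, then each side of $\C$ contains a smooth minimising hypersurface that meets every ray on that side exactly once, transversely. Its dilates foliate that side. If $\C$ is also strictly stable then this \emph{leaf} is, near infinity, the normal graph over $\C$ of a function asymptotic to $c\rho^\ga\varphi$, where $c\neq0$ and $\ga\in\{\ga_-,\ga_+\}$. The cone is \emph{strictly minimising} precisely when $\ga=\ga_+$ on both sides.

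\begin{cor}
\label{min_cor}
For large $N$, the cone $\C$ is strictly minimising.
\end{cor}

\begin{proof}
Take $a=0$, $h=h^\circ$ and $K=K_0$. Let $A$ be the support of an area-minimising current with the same boundary as $\C\cap B_1$. Applying Lemma \ref{comp_lem} to $\pm Z$ and letting $\si_-\to-\infty$ shows that $A\cap\{y\neq0\}\subset\C$. The set $\{y=0\}$ has dimension three, so $A\subset\C$, and the current is $\C\cap B_1$ by the constancy theorem. Thus $\C$ is minimising. If a leaf had $\ga=\ga_-$ then it would satisfy $Z=o(e^{-K_0\si})$ as $\si\to\infty$. The same argument would then place it within $\C$, which is absurd.
\end{proof}

Set $K_N:=\sqrt N/2$, and let $Z_p$ be the truncated distance from the graph of $h_p$. We say that a confined set $A$ is \emph{trapped} with parameter $p$ if it is subminimal on $\{\tau\leq a+e\}$ and
\begin{equation}
\label{trapped}
|Z_p|\leq e^{-K_N\si}\qquad\text{on }A\cap\{\si\geq0\}.
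\end{equation}
For $0\leq a\leq a_0$ and $\si\geq0$ we have $\eta K_N^2\leq1$. So if $A$ is subminimal wherever $Z_p\neq0$, then by Lemma \ref{comp_lem} it is enough to check \eqref{trapped} for large $\si$. A trapped set misses the two connected regions
$$\Omega^\pm_p:=\{\si\geq1,\ \pm Z_p>e^{-K_N\si}\}.$$

\begin{lem}[Thin and thick tori]
\label{loc_lem}
There exist $t_0\in(0,\bar t)$ and $\tau_0>0$ such that the following holds for large $N$. Let
$$\Gamma:=\big([0,a_0]\times\{-t_0\}\big)\cup\big(\{a_0\}\times[-t_0,t_0]\big),$$
and let $A$ be trapped with parameter $p=(a,t)\in\Gamma$. Then
\begin{enumerate}
\item $A\subset\{\tau\geq\tau_0\}$, and $|x|\leq C$ on $A\cap\{\tau\leq a+e\}$,
\item if $t=-t_0$ then $A\cap W=\emptyset$,
\item if $t=t_0$ then some path joins $W$ to $\Omega^-_p$ without meeting $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $R_0$ with $\{d_T\leq\delta\}\subset\{|\xi|\leq R_0\}$, and $b>0$ with $e^{-K_0b}\leq\delta/2$. Let $Z^{x_0}$ be the truncated distance for $h=0$, with $x$ replaced by $x-x_0$ in \eqref{coords}. On each compact interval of $\si$ we have $\cH(0)=O(\ep)$, so Lemma \ref{comp_lem} applies to $Z^{x_0}$, with $K=K_0$, once $N$ is large. By \eqref{trapped} and Lemma \ref{ends_lem}, on $A\cap\{\si=1\}$ we have
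\begin{equation}
\label{slice}
|d_T|\leq Ct_0,\qquad\text{and}\qquad\pm d_T\geq ct_0\ \text{ if }t=\pm t_0,
\end{equation}
when $N$ is large in terms of $t_0$.

Suppose first that $a=a_0$. Fix $\si_*<0$ with $R_0^2e^{\si_*}\leq a_0$, and then fix $t_0$ with $Ct_0\leq e^{-K_0(1+b-\si_*)}$. Comparison on $[\si_*-b,1]$ gives $d_T\leq\delta/2$ on $A$ for $\si_*\leq\si\leq1$.

To go further, let $A_*:=A\cap\{\tau\leq a_0+e^{\si_*}\}$ and consider $F_{x'}:=|x-x'|^2-2\tau$. This has $\cM F_{x'}\geq2$ away from its only critical point $(0,x')$. So its maximum on $A_*$ occurs at that point or on the slice $\si=\si_*$, where $F_0\leq-a_0$. Taking $x'=0$ gives $F_0\leq0$ on $A_*$, and hence $(0,x')\notin A_*$ for $x'\neq0$. For such $x'$ the maximum must occur on the slice, and letting $x'\to0$ gives
$$|x|^2-2\tau\leq-a_0\qquad\text{on }A_*.$$
This proves Part 1 when $a=a_0$.

Now fix $\si'<0$ with $3R_0e^{\si'/2}\leq\min\{ct_0,\delta/2\}$. Suppose $t=-t_0$, and take $|x_0|=3R_0e^{\si'/2}$. By \eqref{slice}, both $Z^0$ and $Z^{x_0}$ are nonpositive on $A$ at $\si=1$. Comparison on $[\si'-b,1]$ shows that both are at most $\delta/2$ on $A$ for $\si'\leq\si\leq1$. The bound on $Z^0$, together with \eqref{trapped}, keeps $A$ away from $W$ for $\si\geq\si'$. At $\si=\si'$ the two bounds put $x$ in two disjoint balls, so this slice of $A$ is empty. The argument with $F_{x'}$ then shows that $A$ has no points with smaller $\tau$. This proves Part 2 and the rest of Part 1.

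Finally, suppose $t=t_0$. Choose $\xi_0$ with $d_T(\xi_0)=-\delta$, and take $x_0=-e^{\si'/2}\xi_0$. By \eqref{slice} we have $Z^{x_0}\geq0$ on $A$ at $\si=1$, and so $Z^{x_0}\geq-\delta/2$ on $A$ for $\si'\leq\si\leq1$. Keeping the direction of $y$ fixed, follow the path
$$x=x_0+e^{\si/2}\xi_0,\qquad\si'\leq\si\leq1.$$
It has $Z^{x_0}=-\delta$, so it misses $A$. It starts at $x=0$, which is in $W$, and ends in $\Omega^-_p$.
\end{proof}

\section{Hypersurfaces of large index}
\label{index_sect}

In this section we prove Theorem \ref{main_thm}. From now on $N$ is fixed and large, and constants may depend on it. We use the monotonicity formula and the compactness, constancy and Allard regularity theorems for varifolds as in \cite{simon_book}. Let $\Theta$ be the density of $\C$, and set $\kappa:=3N/8$ and $\ga:=1-2\kappa$, so that
$$\mu_N<K_N<\kappa,\qquad\ga_-<\ga-2<\ga<\ga_+,\qquad2\ga+n<0.$$

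A \emph{solution} with parameter $p$ will mean a smooth, properly embedded, $G$-invariant minimal hypersurface $\Sigma$ that outside a compact set is the graph of $h_p+f$, where $e^{\kappa\si}f$ has finite $C^{2,1/2}$ norm. A solution has one end and no compact components, so it is connected. It is asymptotic to $\C$, so its area ratios are at most $\Theta$. If $p\in\Gamma$ then it is trapped, and it separates $\Omega^-_p$ from $\Omega^+_p$. In particular it meets the slice $\si=1$.

Convergence of solutions will mean convergence of the parameters, smooth convergence with multiplicity one on compact sets, and convergence of $e^{\kappa\si}f$ in $C^{2,1/2}$ near infinity.

\begin{lem}[Uniform control at infinity]
\label{infty_lem}
There exist $\si_1$ and $C$ with the following property. Let $\mathbf V$ be a $G$-invariant stationary integral varifold with area ratios at most $\Theta$, whose support is trapped with parameter $p\in\Gamma$ and meets the slice $\si=1$. Then for $\si\geq\si_1$ it is the graph of $h_p+f$, with multiplicity one, where $\|e^{(\kappa+1)\si}f\|_{C^3}\leq C$.
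\end{lem}

\begin{proof}
Take any sequence $\mathbf V_i$ of such varifolds and any $\lambda_i\downarrow0$. A subsequential limit of $\lambda_i\mathbf V_i$ is supported in $\C$. It is nonzero, because each $\mathbf V_i$ meets a fixed ball. By the constancy theorem and the area bound, it is $\C$ with multiplicity one. Allard's theorem now gives the graphical representation beyond a uniform $\si_1$, with $f\to0$ in $C^3$ as $\si\to\infty$, uniformly in $\mathbf V$.

Subtracting the equations for $h_p+f$ and $h_p$ gives a linear elliptic equation for $f$, whose coefficients tend uniformly to those of $\mathcal L^\circ$. Fix $\kappa'\in(\mu_N,K_N)$. By \eqref{indicial}, after increasing $\si_1$, this equation has positive strict supersolutions $u$ and $u'$ comparable to $e^{-(\kappa+1)\si}$ and $e^{-\kappa'\si}$. Since $|f|\leq e^{-K_N\si}$, the maximum principle gives $|f|\leq Cu+cu'$ for every $c>0$. We let $c\downarrow0$ and apply interior estimates.
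\end{proof}

\begin{lem}[Compactness or singularity]
\label{cpt_lem}
Let $\Sigma_i$ be solutions with parameters in $\Gamma$ that are disjoint from $W$. A subsequence converges to a stationary integral varifold $\mathbf V$ asymptotic to $\C$, and one of the following holds.
\begin{enumerate}
\item $\mathbf V$ is a solution disjoint from $W$, and $\Sigma_i\to\mathbf V$ as solutions.
\item The singular set of $\mathbf V$ contains a round $(n-3)$-sphere, and the index of $\Sigma_i$ tends to infinity.
\end{enumerate}
\end{lem}

\begin{proof}
The area bound gives a limit $\mathbf V$, to which Lemmas \ref{loc_lem} and \ref{infty_lem} apply. Suppose its support is smooth. The support is then connected, so $\mathbf V$ has multiplicity one, and the convergence is smooth on compact sets by Allard's theorem. Lemma \ref{infty_lem} gives the weighted convergence at infinity. At a point of $W$, the normal to $\mathbf V$ would be fixed by $SO(2)$, and so would lie in $W$. The intersection with $W$ would then be transverse, and $\Sigma_i$ would meet $W$ for large $i$. Thus the first alternative holds.

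Otherwise there is a singular point. It has $y\neq0$ by Lemma \ref{loc_lem}, so its $SO(N)$-orbit is a round $(n-3)$-sphere of singular points. Suppose the index is at most $k$ along a subsequence, and choose $k+1$ disjoint balls centred on this sphere. Along a further subsequence, $\Sigma_i$ is stable in a fixed one of them. By Schoen-Simon \cite{SS}, a limit of smooth embedded stable minimal hypersurfaces with bounded area is smooth and embedded outside a set of dimension at most $n-7$. This is a contradiction.
\end{proof}

\begin{lem}[Existence]
\label{exist_lem}
For every $p\in\Gamma$ there is an area-minimising solution.
\end{lem}

\begin{proof}
Let $D:=\{\si>0,\ Z_p<0\}$. For large $R$, minimise the perimeter in $\overline{B_R}$ among sets that agree with $D$ outside $B_R$. Unions of minimisers are minimisers, so there is a largest one, $E_R$, and it is $G$-invariant. Because the ball is convex, the part of $\partial E_R$ in $\overline{B_R}$ is an area-minimising current whose boundary lies on the graph of $h_p$. Hence $\partial E_R$ is trapped, and $E_R$ contains $\Omega^-_p$ and misses $\Omega^+_p$.

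Using Part 1 of Lemma \ref{loc_lem}, these properties pass to a limit $E$ as $R\to\infty$. The singular set of $\partial E$ has dimension at most $n-7$ and is a union of $(n-3)$-spheres, so it is empty. The blow-downs of $E$ are minimisers converging to the solid cone bounded by $\C$, so the area ratios of $\partial E$ are at most $\Theta$. By Lemma \ref{infty_lem}, $\partial E$ is a solution.
\end{proof}

We next describe the hypersurfaces near a solution $\Sigma$ with parameter $p_0$. Let $\nu$ be the unit normal pointing towards $\Omega^+_{p_0}$. Choose a smooth equivariant vector field $V$ along $\Sigma$ with $V\cdot\nu>0$, equal for large $\si$ to $(0,\nu_T(\theta))$. Choose also a smooth family of equivariant embeddings $\iota_p$ of $\Sigma$, with $\iota_{p_0}$ the identity, that for large $\si$ map onto the graph of $h_p+f$ preserving $(\si,\theta)$. Define
$$\Sigma[p,w]:=\{\iota_p(X)+w(X)V(X)\ :\ X\in\Sigma\},$$
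and let $\Psi(p,w)$ be its mean curvature. For large $\si$, this hypersurface is the graph of $h_p+f+e^{-\si/2}w$.

Let $C^{k,1/2}_\ga$ be the usual weighted H\"older space of invariant functions on $\Sigma$ of size $O(\rho^\ga)$. Because $\cH(h_p)=0$, we can write $\cH(h_p+u)=\int_0^1D\cH(h_p+\lambda u)u\,d\lambda$. It follows that $\Psi$ is a smooth map from a neighbourhood of $(p_0,0)$ in $\R^2\times C^{2,1/2}_\ga$ to $C^{0,1/2}_{\ga-2}$. Its derivative in $w$ at $(p_0,0)$ is $w\mapsto-\cJ\big((V\cdot\nu)w\big)$.

The interval $(\ga_-,\ga_+)$ is free of indicial roots, and contains both $\ga$ and the self-dual weight $(2-n)/2$. By the standard theory of elliptic operators on asymptotically conical manifolds \cite{LM, marshall},
\begin{equation}
\label{fredholm}
\cJ:C^{2,1/2}_\ga\to C^{0,1/2}_{\ga-2}
\end{equation}
is therefore Fredholm of index zero, and its range is the $L^2$-annihilator of its kernel. We call $\Sigma$ \emph{nondegenerate} if the kernel is trivial.

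\begin{lem}[The two ends of $\Gamma$]
\label{endpoints_lem}
There is exactly one solution with parameter $(0,-t_0)$. It is nondegenerate, disjoint from $W$, and diffeomorphic to $S^{n-3}\times S^1\times\R^2$. Every solution with parameter $(a_0,t_0)$ meets $W$.
\end{lem}

\begin{proof}
A solution $\Sigma$ with parameter $(0,-t_0)$ exists by Lemma \ref{exist_lem}, and misses $W$ by Lemma \ref{loc_lem}. By Part 4 of Lemma \ref{ends_lem}, its displacement from $\C$ is asymptotic to $-t_0\rho^{\ga_+}\varphi$. Lemma \ref{comp_lem}, with $h=h^\circ$ and $\si_-\to-\infty$, puts $\Sigma$ in the closed solid cone. It misses the origin, so by the strong maximum principle it lies in the open solid cone.

That region is foliated by the dilates $\lambda S$ of the Hardt-Simon leaf $S$. By Corollary \ref{min_cor}, the leaf parameter $\lambda$ tends to some $\lambda_0\in(0,\infty)$ at infinity along $\Sigma$, where $\lambda_0$ is determined by $t_0$. The strong maximum principle prevents $\lambda$ from having an extremum on $\Sigma$ unless it is constant. Thus $\Sigma=\lambda_0S$, which is a radial graph over the product of $S^{n-3}$ and an open solid torus.

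The Jacobi field $X\cdot\nu$ on $\lambda_0S$ vanishes nowhere, and its size is comparable to $\rho^{\ga_+}$. The quotient of an element of the kernel of \eqref{fredholm} by this field tends to zero at infinity, and so vanishes by the maximum principle.

A solution with parameter $p=(a_0,t_0)$ separates $\Omega^-_p$ from $\Omega^+_p$. The connected set $W$ meets $\Omega^+_p$, and by Part 3 of Lemma \ref{loc_lem} it also meets the side containing $\Omega^-_p$. Hence it meets the solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Let $\cS$ be the space of pairs $(p,\Sigma)$, where $p\in\Gamma$ and $\Sigma$ is a solution with parameter $p$ that is disjoint from $W$ and diffeomorphic to $S^{n-3}\times S^1\times\R^2$. Convergence of solutions preserves the diffeomorphism type. By Lemma \ref{cpt_lem}, it is therefore enough to prove that $\cS$ is not compact.

Suppose that it is compact. For each element of $\cS$, we can cut off a basis of the kernel of \eqref{fredholm} and extend it to $\R^{n+1}$. This gives invariant functions in $C_c^\infty(\R^{n+1})$ whose restrictions span the cokernel. Spanning the cokernel is an open condition, so one finite collection $g_1,\dots,g_k$ serves for all of $\cS$.

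Consider triples $(p,c,\Sigma)$, where $p$ is near $\Gamma$, $c\in\R^k$, and $\Sigma$ satisfies all the conditions above except that its mean curvature is $\sum c_ig_i$. By the implicit function theorem, these form a manifold of dimension $k+2$ near each point of $\cS$. By elliptic regularity, the topology in each chart $\Sigma[p,w]$ agrees with our notion of convergence. So $\cS$ has a relatively compact open neighbourhood $\mathcal U$ in a topological manifold of dimension $k+2$.

The projection $\Pi(p,c,\Sigma):=(p,c)\in\R^{k+2}$ is continuous, and the preimage of $\Gamma\times\{0\}$ is $\cS$. Thus $\Pi(\partial\mathcal U)$ misses the connected set $\Gamma\times\{0\}$, and the mod $2$ degree of $\Pi|_{\mathcal U}$ is constant along it.

By Lemma \ref{endpoints_lem}, the point $((0,-t_0),0)$ has exactly one preimage, and $\Pi$ is a local homeomorphism there by nondegeneracy. The degree at this point is one. The point $((a_0,t_0),0)$ has no preimage, so the degree there is zero. This contradiction completes the proof.
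\end{proof}

\section{A stable hypersurface that does not minimise}
\label{stable_sect}

We prove Theorem \ref{stable_thm} by examining the last stable solution whose hole is still open. Recall that a complete noncompact two-sided minimal hypersurface is stable if and only if it has a positive Jacobi field \cite{FCS}.

\begin{proof}[Proof of Theorem \ref{stable_thm}]
Fix $a=a_0$, and consider the stable solutions that are disjoint from $W$ and have $|t|\leq t_0$. They form a compact set by Lemma \ref{cpt_lem}. There is one with $t=-t_0$, by Lemmas \ref{exist_lem} and \ref{loc_lem}, and none with $t=t_0$. Let $t_1<t_0$ be the largest parameter that occurs. Among those with parameter $t_1$, choose $\Sigma$ to maximise the integral of $e^{-|X|}$ over its inner side. We will use below that all hypersurfaces $\Sigma[p,w]$ near $\Sigma$ also miss $W$.

First we claim that $\Sigma$ is degenerate. If not, then the implicit function theorem gives a smooth family of solutions parametrised by $t$ near $t_1$. By Part 3 of Lemma \ref{ends_lem}, its normal velocity is a Jacobi field that is at least $c\rho^{\ga_+}$ outside a fixed compact set. At $t_1$ this field is positive everywhere, because a Jacobi field on a stable hypersurface has no bounded nodal domain. It remains positive for $t$ slightly larger than $t_1$. This gives stable solutions that contradict the choice of $t_1$.

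Let $J\neq0$ lie in the kernel of \eqref{fredholm}, and let $v$ be a positive Jacobi field. Take a standard radial cut-off function $\chi_R$ between radii $R$ and $2R$. Then
$$\int_\Sigma v^2\left|\nabla\frac{\chi_RJ}{v}\right|^2=\int_\Sigma J^2|\nabla\chi_R|^2\leq CR^{2\ga+n-2}\to0$$
as $R\to\infty$. So the kernel is spanned by $v$, and we may take $J>0$. As $2\ga+n<0$, we have $J\in L^2(\Sigma)$.

Fix a nonzero, nonnegative, invariant $g\in C_c^\infty(\Sigma)$. By the implicit function theorem, the equations
$$\Psi((a_0,t),w)=\Lambda g,\qquad\int_\Sigma gw=s$$
have a unique small solution $w(t,s)$, $\Lambda(t,s)$ for $(t,s)$ near $(t_1,0)$. Differentiating in $s$ at $(t_1,0)$ and pairing with $J$ shows that $\partial_s\Lambda=0$ there. Hence $(V\cdot\nu)\partial_sw$ is a positive multiple of $J$.

Next we claim that $\partial_t\Lambda<0$ at $(t_1,0)$. The normal velocity $U$ in the $t$ direction satisfies $\cJ U=-(\partial_t\Lambda)g$, and is at least $c\rho^{\ga_+}$ near infinity. After adding a large multiple of $J$, we may assume that $U>0$. If $\partial_t\Lambda\geq0$ then
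$$\operatorname{div}\big(U^2\nabla(J/U)\big)=-J\,\cJ U\geq0.$$
Since $J/U$ is positive and tends to zero at infinity, this violates the maximum principle.

We can therefore solve $\Lambda(t,s)=0$ for $t=t(s)$, which gives a smooth family of solutions $\Sigma_s$. If $s$ is small and $t'(s)\geq0$, then $\Sigma_s$ is stable. To see this, note that its normal velocity $J_s$ is a Jacobi field with $J_s\geq-C\rho^\ga$. By \eqref{indicial}, outside a ball that does not depend on $s$ there is a positive strict supersolution comparable to $\rho^{\ga'}$, for any fixed $\ga'\in(\ga,\ga_+)$. Inside this ball, $J_s>0$ by continuity. The maximum principle then gives $J_s>0$ everywhere.

For small $s>0$, the weighted volume enclosed by $\Sigma_s$ exceeds that enclosed by $\Sigma$. By the choice of $\Sigma$, we cannot have both $t(s)\geq t_1$ and $t'(s)\geq0$. It follows that $t(s)<t_1$ for all small $s>0$. Otherwise the maximum of $t$ over $[0,s]$ would be attained in $(0,s]$, at a point where both inequalities hold. Since $\partial_t\Lambda<0$, we conclude that
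\begin{equation}
\label{negative}
\Lambda(t_1,s)<0\qquad\text{for all small }s>0.
\end{equation}

Finally, fix a small $s_0>0$ and consider the compactly supported deformations
$$\Sigma[(a_0,t_1),\chi_Rw(t_1,s)],\qquad0\leq s\leq s_0.$$
We compute their change in area by integrating the first variation in $s$. On $\{\rho\leq R\}$ the mean curvature is $\Lambda(t_1,s)g$, and the normal velocity is positive on the support of $g$. By \eqref{negative}, this region contributes a negative amount that is independent of large $R$. On $\{R\leq\rho\leq2R\}$ the mean curvature is $O(R^{\ga-2})$ and the velocity is $O(R^\ga)$, so the contribution is $O(R^{2\ga+n-2})$. For large $R$ the total change in area is negative, and so $\Sigma$ is not area-minimising.
\end{proof}

\end{document}
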